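\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{coro}[theorem]{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{rem}[prop]{Remark}

\title[Degenerate profiles and blow-up sets for the heat equation]{Existence of all the degenerate blow-up profiles and of new blow-up sets for the nonlinear heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

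\begin{document}

\begin{abstract}
We study the equation $\partial_tu=\Delta u+|u|^{p-1}u$ in $\R^N$, $p>1$. In the Sobolev subcritical range, the possible behaviors near a blow-up point were listed in the early 1990s. We prove that every entry of this list, degenerate or not, is realized by a positive solution with smooth compactly supported initial data and a single blow-up point. This includes the profiles which are logarithmic in some directions only. For every $p>1$, we also obtain the final profile $[(p-1)\psi]^{-1/(p-1)}$, where $\psi\ge0$ is any analytic function with an isolated zero at which its Hessian vanishes. The proof consists in linearizing around an approximate solution of arbitrarily high order, and in trapping the remainder in a shrinking set by means of finitely many parameters in the initial data. The same proof shows that every closed homogeneous submanifold of $\R^N$ of positive codimension, and every compact isoparametric hypersurface of a sphere, is the blow-up set of a solution of the Cauchy problem.
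\end{abstract}

\maketitle

\section{Introduction and statement of the results}

This paper deals with nonnegative solutions of
\begin{equation}\label{equ}
\partial_tu=\Delta u+|u|^{p-1}u,\qquad u(\cdot,0)=u_0\in L^\infty(\R^N),
\end{equation}
where $N\ge1$ and $p>1$. If the maximal existence time $T$ is finite, then $\|u(t)\|_{L^\infty}\to\infty$ as $t\to T$. A point $a$ is a blow-up point if $u$ is unbounded in every neighborhood of $(a,T)$. We set $\kappa=(p-1)^{-1/(p-1)}$.

Assume for a moment that $(N-2)p<N+2$, and let $a$ be a blow-up point. By Giga and Kohn \cite{GK}, $(T-t)^{1/(p-1)}u(a+y\sqrt{T-t},t)\to\kappa$. This was refined by Filippas, Kohn and Liu \cite{FK,FL}, and by Herrero and Vel\'azquez \cite{HV,V92,V93}. Unless $u$ is independent of $x$, one of the following holds as $t\to T$, locally uniformly in $z$. Either, after a rotation and for some $l\in\{1,\dots,N\}$,
\begin{equation}\label{log}
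(T-t)^{\frac1{p-1}}u\big(a+z\sqrt{(T-t)|\log(T-t)|},t\big)\to\Big(p-1+\frac{(p-1)^2}{4p}\sum_{i=1}^lz_i^2\Big)^{-\frac1{p-1}},
\end{equation}
or, for some nonzero homogeneous polynomial $B\ge0$ of even degree $m\ge4$,
\begin{equation}\label{flat}
(T-t)^{\frac1{p-1}}u\big(a+z(T-t)^{\frac1m},t\big)\to\big(p-1+B(z)\big)^{-\frac1{p-1}}.
\end{equation}
The profile is called \emph{degenerate} if $l<N$ in \eqref{log}, or if $B$ has a nontrivial zero in \eqref{flat}. A blow-up point with a nondegenerate profile is isolated \cite{V92}.

The classification does not say which of these behaviors occur. When $N=1$ they all do, by Bricmont and Kupiainen \cite{BK}. For \eqref{log} with $l=N$, see also Merle and Zaag \cite{MZ97}. For a long time, the only degenerate examples came from solutions with a continuous symmetry, at non-isolated blow-up points, and Matano asked whether there are others (see \cite[Section 1.1]{MZ}). The first one is due to Merle and Zaag \cite{MZ}. For $N=2$, they construct a solution blowing up only at the origin, with $B$ a multiple of $z_1^2z_2^2$. They also list, without detailed proofs, extensions to positive definite forms and to some families of products. To our knowledge, the question has remained open for a general form $B$, and no isolated blow-up point satisfying \eqref{log} with $l<N$ is known. The anisotropic solutions of \cite{MRS,CMR} are supercritical and of a different nature.

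Our aim is to settle all the cases. We set
\[
\omega(s)=\frac{p-1}{8p}\,\frac{s^2}{|\log s|}\quad(0<s<1),\qquad\omega(0)=0,
\]
and write $x=(x',x'')\in\R^l\times\R^{N-l}$. If $l=0$, then $x''=x$ and $|x'|=0$.

\begin{theorem}[Single point blow-up with a prescribed degenerate profile]\label{th1}
Let $0\le l\le N-1$ and $p>1$. If $l\ge3$, assume that $p<\frac{l+2}{l-2}$. Let $\psi$ be a $C^\infty$ function near the origin of $\R^{N-l}$ such that
\begin{equation}\label{psi}
c|x''|^K\le\psi(x'')\le C|x''|^4
\end{equation}
for some $c,C>0$ and $K\ge4$. Then, for every small $T>0$, there is a nonnegative $u_0\in C_c^\infty(\R^N)$ for which the solution $u$ of \eqref{equ} blows up at time $T$ and has the following properties.
\begin{itemize}
\item[(i)] As $(x,t)\to(0,T)$,
\begin{equation}\label{prof1}
u(x,t)=(1+o(1))\,\kappa\big(T-t+\omega(|x'|)+\psi(x'')\big)^{-\frac1{p-1}}.
\end{equation}
\item[(ii)] The origin is the only blow-up point.
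\item[(iii)] The limit $u^*(x)=\lim_{t\to T}u(x,t)$ exists for $x\ne0$, and
\[
u^*(x)\sim\kappa\big(\omega(|x'|)+\psi(x'')\big)^{-\frac1{p-1}}\quad\text{as }x\to0.
\]
\end{itemize}
\end{theorem}

\begin{coro}[Every case of the classification occurs]\label{co1}
Let $N\ge1$.
\begin{itemize}
\item[(i)] For every $p>1$ and every nonzero homogeneous polynomial $B\ge0$ of even degree $m\ge4$, there is a solution satisfying \eqref{flat}.
\item[(ii)] For every $l\in\{1,\dots,N\}$ and every $p>1$ with $(l-2)p<l+2$, there is a solution satisfying \eqref{log}.
\end{itemize}
In both cases $0\le u_0\in C_c^\infty(\R^N)$, and $a$ is the only blow-up point.
\end{coro}

\begin{rem}
For $l=0$ and subcritical $p$, the upper bound in \eqref{psi} is necessary. Indeed, if \eqref{prof1} holds with a smooth $\psi\ge0$ vanishing at $0$, then \cite{GK} forces $D^2\psi(0)=0$, and the cubic terms vanish because $\psi\ge0$. By the \L ojasiewicz inequality, the lower bound holds for every analytic $\psi\ge0$ with an isolated zero at $0$. Such a function therefore occurs in \eqref{prof1} if and only if $D^2\psi(0)=0$.
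\end{rem}

\begin{rem}
The example of \cite{MZ} corresponds to a multiple of $\psi=x_1^2x_2^2+\delta(x_1^6+x_2^6)$ with $\delta$ large. Here any $\delta>0$ is allowed, no symmetry is needed, and $K$ is arbitrary. For instance, $\psi=(x_2^2-x_1^3)^2+|x|^{100}$ gives a final profile concentrated along a cusp.
\end{rem}

\begin{rem}
The restriction on $p$ for $l\ge3$ serves only to quote the radial solution of Proposition \ref{model} below.
\end{rem}

The construction also gives new blow-up sets. The examples we know for \eqref{equ} are built from points \cite{Me} and round spheres \cite{GK,DNZ,Du}, by taking unions and products with Euclidean spaces. Consider a partition of $\R^N$ into \emph{leaves}, of one of the following two kinds.
\begin{itemize}
\item[(H)] The leaves are the orbits of a closed group $G$ of isometries of $\R^N$. Every leaf other than $\R^N$ is called admissible.
\item[(I)] $N\ge3$, and the leaves are the level sets of $x\mapsto(|x|,P(x))$. Here $P$ is a homogeneous polynomial of degree $q\ge1$ with $|\nabla P|^2=q^2|x|^{2q-2}$ and $\Delta P=c_P|x|^{q-2}$ for a constant $c_P$. The leaves on which $|P|<|x|^q$ are called admissible.
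\end{itemize}
By M\"unzner \cite{Mu}, every compact connected isoparametric hypersurface of the unit sphere is an admissible leaf of kind (I). A function is called \emph{invariant} if it is constant on each leaf.

\begin{theorem}[Blow-up on a prescribed union of leaves]\label{th2}
Let $p>1$, let $\Gamma=\Gamma_1\cup\dots\cup\Gamma_k$ be a union of distinct admissible leaves of such a partition, and set $r(x)=\operatorname{dist}(x,\Gamma)$. Assume one of the following:
\begin{itemize}
\item[(a)] $\psi$ is smooth and invariant on some set $\{r<r_1\}$, where it satisfies $cr^K\le\psi\le Cr^4$ with $c,C>0$ and $K\ge4$;
\item[(b)] $\psi=\omega(r)$, and the codimension $l$ of each $\Gamma_i$ satisfies $(l-2)p<l+2$.
\end{itemize}
Then, for every small $T>0$, there is a smooth, bounded and nonnegative $u_0$, supported in $\{r\le1\}$, for which the solution of \eqref{equ} blows up at time $T$ exactly on $\Gamma$, with
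\begin{equation}\label{prof2}
u(x,t)=(1+o(1))\,\kappa\big(T-t+\psi(x)\big)^{-\frac1{p-1}}\quad\text{as }r(x)+T-t\to0.
\end{equation}
Moreover, $u^*=\lim_{t\to T}u(\cdot,t)$ exists outside $\Gamma$, and $u^*\sim\kappa\psi^{-1/(p-1)}$ as $r\to0$.
\end{theorem}

\begin{coro}[New geometries for the blow-up set]\label{co2}
For every $p>1$, each of the following is the blow-up set of a nonnegative solution of \eqref{equ}:
\begin{itemize}
\item[(i)] a circular helix in $\R^3$;
\item[(ii)] the torus $\mathbb S^1\times\mathbb S^1\subset\R^4$, or any closed curve $\{(e^{ijs},e^{ij's}):s\in\R\}$ on it, where $j,j'$ are positive integers;
\item[(iii)] an embedded copy of any homogeneous space of a compact Lie group, for a suitable $N$;
\item[(iv)] any compact connected isoparametric hypersurface of $\mathbb S^{N-1}$.
\end{itemize}
\end{coro}

\begin{rem}
Item (iv) contains the inhomogeneous hypersurfaces of \cite{FKM}, so a connected blow-up set need not be an orbit of a group of isometries. On the other hand, Theorem \ref{th2} gives no new connected hypersurface of $\R^N$. In particular, it says nothing about blow-up on an ellipse in $\R^2$.
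\end{rem}

We now describe the proof. Its scheme is the one by which Tayachi and Zaag \cite{TZ}, building on \cite{BK,MZ97}, obtained a new profile for the heat equation with a critical gradient term. One finds the profile formally and linearizes around it. The remainder is then kept in a shrinking set fitted to the profile, the growing modes being controlled by finitely many parameters in the initial data. As pointed out in \cite{TZ}, the scheme closes only if the rest term is small enough to pay for the passage from the inner region to the region where the profile decays. This balance is the source of their condition $p>3$. For a degenerate profile, the passage costs a large power of $T-t$, and we proceed as follows.
\begin{itemize}
\item[-] We show that the linearized equation can be solved with any order of vanishing at the singularity, with a loss that does not depend on this order (Proposition \ref{lin}).
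\item[-] We make the rest term vanish to an arbitrary order (Proposition \ref{app}). Only the sign of $\psi$ and the bounds \eqref{psi} are used, so the geometry of the zero set of $B$ plays no role.
\item[-] When $l\ge1$, we expand around an exact solution in $l$ variables. This turns logarithmic errors into powers.
\end{itemize}
Several ingredients are borrowed. Expansions in the variable $T-t+\psi(x)$ were used for wave equations by Kichenassamy and Littman \cite{KL} and by Cazenave, Martel and Zhao \cite{CMZ}. There the exact solution is found by solving backward from the singularity, which cannot be done for \eqref{equ}. The use of an exact lower dimensional solution as a profile goes back to Zaag \cite{Z}, and lower dimensional singularities are modulated in the extra variables in \cite{MRS,CMR}. In place of the index argument of \cite{TZ}, we select the parameters by the Lyapunov--Perron formula (see \cite{He}).

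The paper is arranged as follows. Section 2 explains the profile formally. Section 3 fixes the setting. In Section 4 we construct the solution, first assuming two technical propositions and then proving them. Section 5 completes the proofs of the results stated above. The properties of the leaves are checked in the appendix.

\section{A formal approach}

Apart from the notation and the identity \eqref{chain}, nothing in this section is used in the proofs. From now on, functions are written in terms of $\tau=T-t$. With $f(u)=|u|^{p-1}u$, equation \eqref{equ} reads
\[
\cR(u):=\partial_\tau u+\Delta u+f(u)=0.
\]

\subsection{A blow-up time depending on $x''$}
Let $U(x',\sigma)$ be a blow-up solution in $\R^l$, where $\sigma$ is the time left before blow-up. On each slice $\{x''=\text{const}\}$ we place a copy of $U$ which would blow up at time $T+\psi(x'')$. For any smooth $\Psi(x,\sigma)$, the chain rule gives
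\begin{equation}\label{chain}
\cR\big(\Psi(x,\tau+\psi(x''))\big)=\big[\partial_\sigma\Psi+\Delta_{x'}\Psi+f(\Psi)+\cD\Psi\big]_{\sigma=\tau+\psi(x'')},
\end{equation}
where
\[
\cD=\Delta_{x''}+2\nabla\psi\cdot\nabla_{x''}\partial_\sigma+(\Delta\psi)\partial_\sigma+|\nabla\psi|^2\partial_\sigma^2.
\]
For $\Psi=U$, only $\cD U$ remains. Take $l=0$ and $U=\kappa\sigma^{-1/(p-1)}$. Then $\cD U/U^p$ is of size $|\Delta\psi|+|\nabla\psi|^2/\sigma$. Since $\psi\ge0$, we have $|\nabla\psi|^2\le C|x|^2\psi$, so this size is $O(|x|^2)$, even in the directions where $\psi$ is very small. As $|x|^K\le C\sigma$, we gain a positive power of $\sigma$, and we may hope to iterate.

\subsection{Amplification of the errors}
At a point $x$, diffusion acts mainly until $\tau\approx|x|^2$. From then on, a perturbation follows the linearized ordinary differential equation, which multiplies it by about $(|x|^2/\psi(x))^{p/(p-1)}$. This factor may be far larger than the gain just found, so the first ansatz is not accurate enough. However, it is bounded by a fixed power of $1/|x|$. Finitely many corrections should therefore suffice.

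\section{Formulation of the problem}

We prove the two theorems together. For Theorem \ref{th1}, we take $G=\{\mathrm{Id}\}$ and $\Gamma=\{0\}$, so that $r=|x|$ and every function is invariant. We set
\[
\alpha=\frac2{p-1},\qquad\nu=\min(1,p-1),\qquad d=d(x,\tau)=\min\big(1,\sqrt{\tau+r(x)^2}\big).
\]
We always have $\tau<1$, so that $\sqrt\tau\le d\le1$. The target profile is
\[
\varphi=\kappa\big(\tau+\omega(|x'|)+\psi(x'')\big)^{-\frac1{p-1}}\ \text{ in Theorem \ref{th1}},\qquad\varphi=\kappa(\tau+\psi)^{-\frac1{p-1}}\ \text{ in Theorem \ref{th2}}.
\]
We fix $\chi_0\in C^\infty([0,\infty),[0,1])$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The constants $c,C>0$ never depend on $T$.

\subsection{The leaves}
Choose $a_i\in\Gamma_i$, and let $E_i\subset\R^N$ be the vector space normal to $\Gamma_i$ at $a_i$. We use only the following facts, which are checked in the appendix and are obvious when $\Gamma=\{0\}$.
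\begin{itemize}
\item[(P1)] The function $r$ is invariant. The heat semigroup preserves the class of continuous invariant functions with at most exponential growth. If $v,\tilde v$ are smooth and invariant near $\Gamma$, so are $\Delta v$ and $\nabla v\cdot\nabla\tilde v$.
\item[(P2)] There are $r_0\in(0,1)$ and compact groups $G_i\subset O(E_i)$ with the following properties. The set $\{r<r_0\}$ is a disjoint union of tubular neighborhoods of the $\Gamma_i$. Each leaf in the $i$-th tube meets the disc $\{a_i+z:z\in E_i,\ |z|<r_0\}$ in exactly one $G_i$-orbit. An invariant function on this tube is continuous, or smooth, as soon as its restriction to the disc is. If it is smooth, its derivatives are bounded on smaller tubes. Finally, $r^2$ is smooth in the tube, and $\Delta r=(\dim E_i-1)/r+O(1)$.
\item[(P3)] There is a local diffeomorphism $\Xi_i$ of $\R^N$, with $\Xi_i(0)=a_i$ and $D\Xi_i(0)=\mathrm{Id}$, such that $\Xi_i(\zeta+z)$ lies on the leaf of $a_i+z$ for all small $\zeta\in E_i^\perp$ and $z\in E_i$.
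\end{itemize}

\subsection{The model solution}
For $x'\in\R^l$ and $\sigma>0$, let $\rho=(\sigma+|x'|^2)^{1/2}$. The only result on blow-up that our proofs use is the following one, due to Souplet \cite{So}. We state it as in Chabi and Souplet \cite[Theorem 2.1]{CS}, for a pure power.

\begin{prop}[The radial profile]\label{model}
Let $l\ge1$, $p>1$ and $(l-2)p<l+2$. Consider a solution of \eqref{equ} in $\R^l$ which blows up in finite time, and whose initial data are bounded, nonnegative, nonconstant, radial and nonincreasing in $|x'|$. Write it as $U(x',\sigma)$, where $\sigma$ is the time left before blow-up. Then
\begin{equation}\label{U}
U(x',\sigma)=(1+o(1))\,\kappa\big(\sigma+\omega(|x'|)\big)^{-\frac1{p-1}}\quad\text{as }\rho\to0.
\end{equation}
\end{prop}

Large initial data of this kind blow up, and we fix one such $U$. It is radial, positive and smooth. For $l=0$ we set $U=\kappa\sigma^{-1/(p-1)}$. For small $\rho$ and every $\eps>0$, we have
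\begin{equation}\label{Usize}
\frac{c\rho^2}{|\log\rho|}\le\sigma+\omega(|x'|)\le\rho^2,\qquad\text{hence}\qquad c\rho^{-\alpha}\le U\le C_\eps\rho^{-\alpha-\eps}.
\end{equation}

\subsection{The equation of the remainder}
We look for $u=\Phi+h$, where $\Phi\ge0$ is a corrected version of $\varphi$. Then $\cR(u)=0$ becomes
\begin{equation}\label{eqh}
-\partial_\tau h=\Delta h+Vh+Q(h)+\cR(\Phi),
\end{equation}
with
\[
V=p\Phi^{p-1},\qquad Q(h)=f(\Phi+h)-f(\Phi)-Vh.
\]
The evolution runs from $\tau=T$ down to $\tau=0$, and solutions are understood in the sense of the Duhamel formula. We have to choose $h(\cdot,T)$ so that $h$ remains negligible with respect to $\Phi$ near $\Gamma$.

\section{Existence}

\subsection{Construction of the solution assuming two technical results}

\begin{defi}[Potentials and approximate solutions]
Let $\Lambda>0$ and $K\ge2$. A continuous invariant function $V$ on $\R^N\times(0,\tau_*]$, $\tau_*<1$, is \emph{of class $(\Lambda,K)$} if
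\begin{equation}\label{V12}
0\le V\le\frac\Lambda\tau,\qquad V\le Cd^{-K},
\end{equation}
and if, for each $i$,
\begin{equation}\label{V3}
\tau V(a_i+\sqrt\tau\,y,\tau)\to\frac p{p-1}\quad\text{as }\tau\to0,\text{ locally uniformly in }y\in\R^N.
\end{equation}
We then set
\[
L=(K-2)\Lambda.
\]
An \emph{approximate solution of order $M$ and class $(\Lambda,K)$} is a smooth invariant function $\Phi\ge0$ on $\R^N\times(0,\tau_*]$, vanishing for $r\ge r_0/2$, such that $p\Phi^{p-1}$ is of class $(\Lambda,K)$ and $|\cR(\Phi)|\le Cd^{M-2}$.
\end{defi}

The next two propositions are proved in Subsection \ref{tech}.

\begin{prop}[Approximate solutions]\label{app}
Let $\Lambda=3^{p-1}p/(p-1)$.
\begin{itemize}
\item[(i)] In the setting of Theorem \ref{th1} or of Theorem \ref{th2}(a), for every $M\ge2$ there is an approximate solution $\Phi$ of order $M$ and class $(\Lambda,K)$.
\item[(ii)] In the setting of Theorem \ref{th2}(b), there is an approximate solution $\Phi$ of order $\frac12-\alpha$ which is of class $(\Lambda,K)$ for every $K>2$.
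\end{itemize}
In both cases $\Phi/\varphi\to1$ as $d\to0$.
\end{prop}

\begin{prop}[The linear problem]\label{lin}
Let $V$ be of class $(\Lambda,K)$, and let $\gamma\in\R$ satisfy
\begin{equation}\label{nonres}
\gamma+\frac{2p}{p-1}\notin\{0,1,2,\dots\}.
\end{equation}
There are $T_0,C>0$ such that the following holds for $T\le T_0$. To each continuous invariant function $F$ on $\R^N\times(0,T]$ with
\[
\|F\|:=\sup\,\tau^{1/2}d^{1-\gamma}|F|<\infty,
\]
one can associate, linearly in $F$, a continuous invariant solution $h=\mathcal TF$ of
\begin{equation}\label{eqlin}
-\partial_\tau h=\Delta h+Vh+F\quad\text{in }\R^N\times(0,T]
\end{equation}
such that:
\begin{itemize}
\item[(i)] $h(\cdot,T)$ is smooth and supported in $\{r\le C\sqrt T\}$;
\item[(ii)] $|h|\le C\|F\|\,d^{\gamma-L}$.
\end{itemize}
\end{prop}

The point is that the loss $L$ depends neither on $\gamma$ nor on the order $M$ in Proposition \ref{app}.

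\begin{defi}[The shrinking set]
For $\mu>-\alpha$, let $\vartheta_\mu$ be the set of continuous invariant functions $h$ on $\R^N\times(0,T]$ such that $\|h\|_\mu:=\sup d^{-\mu}|h|\le1$.
\end{defi}

If $h\in\vartheta_\mu$, then $\tau^{1/(p-1)}h\to0$ uniformly as $\tau\to0$. Thus this set shrinks to zero in similarity variables.

\begin{prop}[A solution trapped in $\vartheta_\mu$]\label{trap}
Let $\Phi$ be an approximate solution of order $M$ and class $(\Lambda,K)$, and assume that
\begin{equation}\label{mu}
-\alpha+\frac{L+K-2}\nu<\mu<M-L.
\end{equation}
Then, for every small $T$, there is $h\in\vartheta_\mu$ such that $u=\Phi+h$ solves \eqref{equ} for $t\in[0,T)$. Its initial data are smooth, bounded, nonnegative and supported in $\{r\le r_0\}$.
\end{prop}

\begin{proof}
Increasing $\mu$ slightly, we may assume that $\gamma=\mu+L$ satisfies \eqref{nonres}. By \eqref{mu}, there is $\eta\in(0,1]$ such that
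\[
M\ge\gamma+\eta,\qquad\nu(\mu+\alpha)\ge L+K-2+\eta.
\]
Let $h\in\vartheta_\mu$. Since $\mu>-\alpha\ge-K/(p-1)$, we have $\Phi+|h|\le Cd^{-K/(p-1)}$ by \eqref{V12}. Hence
\[
|f'(\Phi+h)-f'(\Phi)|\le C(\Phi+|h|)^{p-1-\nu}|h|^\nu\le Cd^{-K+\nu(\mu+\alpha)}\le Cd^{L-2+\eta}.
\]
It follows that, for $h_1,h_2\in\vartheta_\mu$,
\[
|Q(h_1)-Q(h_2)|\le Cd^{\gamma-2+\eta}\|h_1-h_2\|_\mu,\qquad|\cR(\Phi)|\le Cd^{\gamma-2+\eta}.
\]
Since $d\ge\sqrt\tau$, we have $d^{\gamma-2+\eta}\le T^{\eta/2}\tau^{-1/2}d^{\gamma-1}$. By Proposition \ref{lin}, the map $h\mapsto\mathcal T(Q(h)+\cR(\Phi))$ has Lipschitz constant at most $CT^{\eta/2}$ on $\vartheta_\mu$, and it sends $0$ to a function of norm at most $CT^{\eta/2}$. For small $T$ it has a fixed point $h\in\vartheta_\mu$, which solves \eqref{eqh}.

The function $u=\Phi+h$ satisfies the Duhamel formula for \eqref{equ}, and is bounded for $t\le T'$ whenever $T'<T$. It is therefore the classical solution with data $u_0=\Phi(\cdot,T)+h(\cdot,T)$. These data are smooth and bounded, and have the stated support. On the support of $h(\cdot,T)$ we have $r\le C\sqrt T$. There, $\Phi(\cdot,T)\ge cT^{-\alpha/2}$ by \eqref{V3} and (P2), while $|h(\cdot,T)|\le CT^{\mu/2}$. As $\mu>-\alpha$, we get $u_0\ge0$ for small $T$.
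\end{proof}

\subsection{Proofs of the technical results}\label{tech}
We prove Proposition \ref{lin} in the first three parts below. It is then used, in dimension $l$, to prove Proposition \ref{app} in the last two.

\subsubsection{Preliminary estimates}
Let $h$ solve $-\partial_\tau h=\Delta h+\tilde Vh+F$ on $[\tau,\bar\tau]$, where $0\le\tilde V(x,\sigma)\le\lambda(\sigma)$ and $h,F$ grow at most exponentially in $x$. Iterating the Duhamel formula and using the positivity of the heat kernel, we get
\begin{equation}\label{comp}
|h(\tau)|\le\exp\Big(\int_\tau^{\bar\tau}\lambda\Big)\Big[e^{(\bar\tau-\tau)\Delta}|h(\bar\tau)|+\int_\tau^{\bar\tau}e^{(\sigma-\tau)\Delta}|F(\sigma)|\,d\sigma\Big].
\end{equation}
The functions $r$ and $d(\cdot,\sigma)$ are $1$-Lipschitz, and $d(\cdot,\sigma)\ge\sqrt\sigma$. In particular, the ratio $d(\tilde x,\sigma)/d(x,\sigma)$ and its inverse are at most $1+|x-\tilde x|/\sqrt\sigma$. Hence, for $0<s\le\sigma<1$, $j\in\R$ and $\ell\ge0$,
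\begin{gather}
e^{s\Delta}e^{r/\sqrt\sigma}\le Ce^{r/\sqrt\sigma},\label{w1}\\
e^{s\Delta}\big[\mathbf 1_{\{|\cdot-x|\ge\ell\}}\,d(\cdot,\sigma)^j\big](x)\le C_j\,e^{-\ell^2/(8\sigma)}d(x,\sigma)^j.\label{w2}
\end{gather}

\subsubsection{Reduction to finitely many modes and choice of the initial data}
Let $V$ and $\gamma$ be as in Proposition \ref{lin}. Put $\tau_n=Te^{-n}$ for $n\ge0$. Let $X_n$ be the Banach space of continuous invariant functions $v$ on $\R^N$ such that
\[
\|v\|_{X_n}=\sup e^{-r/\sqrt{\tau_n}}|v|<\infty.
\]
Let $S_n:X_n\to X_{n+1}$ be $e^{\gamma/2}$ times the solution operator of \eqref{eqlin} with $F=0$, from $\tau_n$ to $\tau_{n+1}$. It preserves invariance by (P1). By \eqref{V12}, \eqref{comp} and \eqref{w1},
\begin{equation}\label{Sn}
|S_nv|\le Ce^{r/\sqrt{\tau_n}}\|v\|_{X_n}.
\end{equation}

We compare $S_n$ with an operator independent of $n$. Let $X$ be the space of $k$-tuples $g=(g^i)$, where $g^i$ is a continuous $G_i$-invariant function on $E_i$ and $e^{-|y|}g^i(y)\to0$ at infinity. Its norm is $\max_i\sup e^{-|y|}|g^i|$. With $b=\frac\gamma2+\frac p{p-1}$, we define
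\[
(Ag)^i(y)=e^b\big(e^{(1-1/e)\Delta}g^i\big)(y/\sqrt e),
\]
where $\Delta$ is the Laplacian of $E_i$. By Mehler's formula, $e^{-b}A$ is the time-one map of the semigroup generated by $\Delta-\frac12y\cdot\nabla$. We have
\begin{equation}\label{Abound}
|(Ag)^i(y)|+|\nabla(Ag)^i(y)|\le Ce^{|y|/\sqrt e}\|g\|_X.
\end{equation}

\begin{lem}[The limiting dynamics]\label{auto}
There is a finite dimensional space $Z\subset X$, consisting of smooth compactly supported functions, with the following property. To each bounded sequence $(\xi_n)_{n\ge0}$ in $X$ one can associate linearly a sequence $(g_n)_{n\ge0}$ such that
\[
g_{n+1}=Ag_n+\xi_n,\qquad g_0\in Z,\qquad\sup\|g_n\|_X\le C\sup\|\xi_n\|_X.
\]
\end{lem}

\begin{proof}
By \eqref{Abound} and Ascoli's theorem, $A$ is compact. The components of an eigenfunction belong to $L^2(e^{-|y|^2/4}dy)$, where $\Delta-\frac12y\cdot\nabla$ has the eigenvalues $-j/2$, $j=0,1,\dots$ Thus the nonzero spectrum of $A$ is contained in $\{e^{b-j/2}:j=0,1,\dots\}$. By \eqref{nonres}, it avoids the unit circle. Hence $X=X_+\oplus X_-$, with spectral projections $\Pi_\pm$, where $X_+$ is finite dimensional and the norms of $A^n|_{X_-}$ and $(A|_{X_+})^{-n}$ decay geometrically.

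Smooth compactly supported functions are dense in $X$, so $\Pi_+$ maps them onto $X_+$. Let $Z$ be spanned by such preimages of a basis of $X_+$. Then $X=Z\oplus X_-$. The sequence
\[
\tilde g_n=\sum_{0\le j<n}A^{n-1-j}\Pi_-\xi_j-\sum_{j\ge n}A^{n-1-j}\Pi_+\xi_j
\]
satisfies the recursion and the bound. Write $\tilde g_0=g_0+g_-$ with $g_0\in Z$ and $g_-\in X_-$. Then $g_n=\tilde g_n-A^ng_-$ has all the required properties.
\end{proof}

Take $T$ so small that $2T^{1/4}<r_0$, and put $\chi_n(y)=\chi_0(\tau_n^{1/4}|y|)$ for $y\in E_i$. We define $J_n:X_n\to X$ by
\[
(J_nv)^i(y)=\chi_n(y)\,v(a_i+\sqrt{\tau_n}\,y).
\]
For $g\in X$, let $I_ng\in X_n$ be the invariant function which vanishes for $r\ge r_0$ and equals $\chi_n(y)g^i(y)$ at the point $a_i+\sqrt{\tau_n}\,y$ of the $i$-th disc. By (P2), both operators are well defined and have norm at most $1$.

\begin{lem}[Comparison with the limiting dynamics]\label{conv}
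As $T\to0$,
\[
\sup_{n\ge0}\Big(\|S_n-I_{n+1}AJ_n\|_{X_n\to X_{n+1}}+\|A(\mathrm{Id}-J_nI_n)\|_{X\to X}\Big)\to0.
\]
\end{lem}

\begin{proof}
Let $\|v\|_{X_n}\le1$ and $\ell>0$. By \eqref{Sn} and \eqref{Abound}, both $S_nv$ and $I_{n+1}AJ_nv$ are bounded by $Ce^{r/\sqrt{\tau_n}}$. Therefore the region $r\ge\ell\sqrt{\tau_{n+1}}$ contributes at most $C\exp(-(1-e^{-1/2})\ell)$ to the norm of their difference in $X_{n+1}$. By (P2), it remains to show that, for fixed $\ell$, the difference is $o(1)$ at the points
\[
x=a_i+\sqrt{\tau_{n+1}}\,y,\qquad y\in E_i,\ |y|\le\ell.
\]
Here and below, $o(1)$ refers to $\tau_n\to0$ and is uniform in $v$ and $y$.

We first replace $V$ by $\bar V=p/((p-1)\tau)$. By \eqref{comp}, this changes $S_nv(x)$ by at most
\[
C\int_{\tau_{n+1}}^{\tau_n}e^{(\sigma-\tau_{n+1})\Delta}\big[|V-\bar V|(\cdot,\sigma)\,e^{r/\sqrt{\tau_n}}\big](x)\,d\sigma.
\]
After a dilation by $\sqrt{\tau_n}$ about $a_i$, the function $\tau_n|V-\bar V|$ is bounded and tends to $0$ locally uniformly, by \eqref{V12} and \eqref{V3}. So this term is $o(1)$. If $\mathcal K$ is the heat kernel of $\R^N$ at time $1-1/e$, we obtain
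\[
S_nv(x)=e^b\int_{\R^N}\mathcal K(y/\sqrt e-\tilde y)\,v(a_i+\sqrt{\tau_n}\,\tilde y)\,d\tilde y+o(1).
\]
Since $|v(a_i+\sqrt{\tau_n}\,\tilde y)|\le e^{|\tilde y|}$, the exterior of a large ball contributes arbitrarily little to this integral, uniformly in $v$ and $n$. Inside the ball, we substitute
\[
a_i+\sqrt{\tau_n}\,\tilde y=\Xi_i\big(\sqrt{\tau_n}(\zeta+z)\big),\qquad\zeta\in E_i^\perp,\ z\in E_i.
\]
By (P3), the map $\zeta+z\mapsto\tilde y$ tends to the identity in $C^1_{\rm loc}$, and the value of $v$ is exactly $v(a_i+\sqrt{\tau_n}\,z)$. Using the continuity of $\mathcal K$, we get
\[
S_nv(x)=e^b\int_{E_i}\int_{E_i^\perp}\mathcal K(y/\sqrt e-z-\zeta)\,(J_nv)^i(z)\,d\zeta\,dz+o(1)=(AJ_nv)^i(y)+o(1).
\]
As $\chi_{n+1}(y)=1$ for small $T$, the first norm tends to $0$.

For the second one, let $\|g\|_X\le1$. The function $(\mathrm{Id}-J_nI_n)g=(1-\chi_n^2)g$ is bounded by $e^{|y|}$ and vanishes for $|y|\le\tau_n^{-1/4}$. Its image under $A$ is $o(1)$ for $|y|\le\ell$, by the Gaussian decay of the kernel. The region $|y|\ge\ell$ is handled by \eqref{Abound}, as before.
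\end{proof}

We can now choose the initial data.

\begin{lem}[Control of the inner region]\label{inner}
For small $T$, there is a linear map $F\mapsto h$, where $h$ is a continuous invariant solution of \eqref{eqlin} satisfying item (i) of Proposition \ref{lin}, such that, if $\|F\|\le1$,
\begin{equation}\label{est1}
|h(\cdot,T)|\le Cd(\cdot,T)^\gamma,\qquad|h(x,\tau)|\le C\tau^{\gamma/2}e^{r(x)/\sqrt\tau}\quad(0<\tau\le T).
\end{equation}
\end{lem}

\begin{proof}
In terms of $h_n=\tau_n^{-\gamma/2}h(\cdot,\tau_n)$, equation \eqref{eqlin} gives
\begin{equation}\label{rec}
h_{n+1}-S_nh_n=F_{n+1},\qquad n\ge0,
\end{equation}
where $\tau_{n+1}^{\gamma/2}F_{n+1}$ is the value at $\tau_{n+1}$ of the solution of \eqref{eqlin} which vanishes at $\tau_n$. Since $1\le d/\sqrt\tau\le1+r/\sqrt\tau$, we have
\begin{equation}\label{Fn}
|F(x,\tau)|\le C\tau_n^{\gamma/2-1}e^{r(x)/\sqrt{\tau_n}}\quad\text{for }\tau\in[\tau_{n+1},\tau_n].
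\end{equation}
By \eqref{comp} and \eqref{w1}, it follows that $\|F_n\|_{X_n}\le C$.

Let us solve \eqref{rec} for an arbitrary bounded sequence $F_n\in X_n$, $n\ge1$. Put $F_0=0$, apply Lemma \ref{auto} with $\xi_n=AJ_nF_n$, and set $\tilde h_n=F_n+I_ng_n$. Then $\tilde h_0\in I_0Z$, and
\[
\tilde h_{n+1}-S_n\tilde h_n-F_{n+1}=(I_{n+1}AJ_n-S_n)\tilde h_n+I_{n+1}A(\mathrm{Id}-J_nI_n)g_n.
\]
By Lemma \ref{conv}, for small $T$ the right-hand side has norm at most $\frac12\sup_j\|F_j\|_{X_j}$. A Neumann series now gives an exact solution of \eqref{rec}, linear in $(F_n)$, such that
\[
h_0\in I_0Z,\qquad\sup\|h_n\|_{X_n}\le C\sup\|F_n\|_{X_n}.
\]

Let $h$ be the solution of \eqref{eqlin} with $h(\cdot,T)=T^{\gamma/2}h_0$. Since $Z$ is a fixed finite dimensional space of smooth compactly supported functions, $h(\cdot,T)$ is smooth and supported in $\{r\le C\sqrt T\}$. On that set $d(\cdot,T)$ is comparable to $\sqrt T$, which gives the first bound in \eqref{est1}. The second bound holds at the times $\tau_n$, and between them by \eqref{comp}, \eqref{w1} and \eqref{Fn}.
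\end{proof}

\subsubsection{The intermediate and outer regions}

\begin{proof}[Proof of Proposition \ref{lin}]
Let $\|F\|\le1$, and let $h$ be given by Lemma \ref{inner}. Only item (ii) remains to be proved. We fix $(x,\tau)$ and write $d_0=d(x,\tau)$. If $\tau\le\bar\tau\le\min(T,d_0^2)$, then
\begin{equation}\label{dd}
d_0\le d(x,\sigma)\le\sqrt2\,d_0\quad\text{for }\sigma\in[\tau,\bar\tau].
\end{equation}
Hence \eqref{w2}, with $\ell=0$, gives
\begin{equation}\label{source}
\int_\tau^{\bar\tau}e^{(\sigma-\tau)\Delta}|F(\sigma)|(x)\,d\sigma\le Cd_0^{\gamma-1}\int_0^{\bar\tau}\sigma^{-1/2}d\sigma\le Cd_0^\gamma.
\end{equation}

\medskip
\noindent\textbf{Step 1: A polynomial bound.} We claim that
\begin{equation}\label{est2}
|h|\le Cd^{\gamma+2\Lambda}\tau^{-\Lambda}.
\end{equation}
Take $\bar\tau=\min(T,d_0^2)$. Then $e^{(\bar\tau-\tau)\Delta}|h(\bar\tau)|(x)\le Cd_0^\gamma$. Indeed, if $\bar\tau=T$, this follows from the first bound in \eqref{est1}, together with \eqref{w2} and \eqref{dd}. Otherwise $\bar\tau=d_0^2<1$ and $r(x)\le\sqrt{\bar\tau}$, and we use the second bound in \eqref{est1} and \eqref{w1}. We now apply \eqref{comp} with $\lambda(\sigma)=\Lambda/\sigma$. The exponential factor is at most $(d_0^2/\tau)^\Lambda$, and \eqref{est2} follows from \eqref{source}.

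\medskip
\noindent\textbf{Step 2: The growth stops at $\tau\approx d^K$.} If $\tau\ge d_0^K/4$, item (ii) follows from \eqref{est2}. Assume that $\tau<d_0^K/4$. Then $\tau<d_0^2/4$, so that $r(x)\ge\frac{\sqrt3}2d_0$. The set $\Omega=\{r<d_0/2\}$ is therefore at distance at least $d_0/3$ from $x$. We take $\bar\tau=\min(T,d_0^K)$ and write the equation as
\[
-\partial_\tau h=\Delta h+(1-\mathbf 1_\Omega)Vh+(F+\mathbf 1_\Omega Vh).
\]
By \eqref{V12}, $(1-\mathbf 1_\Omega)V\le Cd_0^{-K}$, so the exponential factor in \eqref{comp} is now bounded. There are three terms to estimate. The contribution of $F$ is given by \eqref{source}. The contribution of $h(\bar\tau)$ is at most $Cd_0^\gamma$ if $\bar\tau=T$, as in Step 1. If $\bar\tau=d_0^K$, then by \eqref{est2}, \eqref{w2} and \eqref{dd} it is at most
\[
Cd_0^{\gamma+2\Lambda-K\Lambda}=Cd_0^{\gamma-L}.
\]
Finally, we use $V\le\Lambda/\sigma$, \eqref{est2}, and \eqref{w2} with $\ell=d_0/3$. The contribution of $\mathbf 1_\Omega Vh$ is then at most
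\[
Cd_0^{\gamma+2\Lambda}\int_0^\infty\sigma^{-1-\Lambda}e^{-d_0^2/(72\sigma)}\,d\sigma\le Cd_0^\gamma.
\]
Since $d_0\le1$, the proposition is proved.
\end{proof}

\subsubsection{Parabolic regularity for the model solution}
For $\gamma\in\R$, let $\cS^\gamma$ be the class of smooth functions $g(x',\sigma)$, defined for $\sigma>0$ and $\rho$ small, such that
\[
|\partial_{x'}^\beta\partial_\sigma^ng|\le C_{\beta,n,\eps}\,\rho^{\gamma-|\beta|-2n-\eps}\quad\text{for all }\beta,\ n\text{ and }\eps>0.
\]
The range of $\rho$ may depend on $g$. It will be reduced only finitely many times. The linearized operator around $U$ is
\[
\cH=\partial_\sigma+\Delta_{x'}+pU^{p-1}.
\]

\begin{lem}[Regularity of $U$ and inversion of $\cH$]\label{reg}
$ $
\begin{itemize}
\item[(i)] $U^j\in\cS^{-j\alpha}$ for every $j\in\R$.
\item[(ii)] If $F\in\cS^{\gamma-2}$ and $\gamma'<\gamma$, there is $g\in\cS^{\gamma'}$ such that $\cH g=-F$ for small $\rho$.
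\end{itemize}
\end{lem}

\begin{proof}
Let first $l=0$. Item (i) is explicit. For (ii), take
\[
g(\sigma)=-\sigma^{-\frac p{p-1}}\int_{\sigma_1}^\sigma s^{\frac p{p-1}}F(s)\,ds,
\]
with $\sigma_1=0$ if $\frac\gamma2+\frac p{p-1}>0$, and with a small $\sigma_1>0$ otherwise. Then $|g|\le C_\eps\sigma^{\gamma/2-\eps}$, and the derivatives are estimated from the equation.

Let now $l\ge1$. Fix $\eps>0$ and a point $(x_0',\sigma_0)$ at which $\rho$ takes a small value $\rho_0$. Set $\ell=\rho_0^{1+\eps}/4$, and consider the cylinder
\[
\mathcal Q=\{|x'-x_0'|\le\ell,\ \sigma_0\le\sigma\le\sigma_0+\ell^2\},
\]
which lies in the past of that point. On $\mathcal Q$ we have $\rho_0/2\le\rho\le2\rho_0$.

(i) On $\mathcal Q$, the function $\sigma+\omega(|x'|)$ varies by at most $C\rho_0^{2+\eps}$. By \eqref{U} and \eqref{Usize}, the function
\[
\tilde U(y,s)=U(x_0'+\ell y,\sigma_0+\ell^2s)/U(x_0',\sigma_0),\qquad|y|\le1,\ 0\le s\le1,
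\]
lies between two positive constants, which depend on $\eps$ but not on the point. It solves
\[
\partial_s\tilde U+\Delta\tilde U+\lambda_0\tilde U^p=0,\qquad\lambda_0=\ell^2U(x_0',\sigma_0)^{p-1}\le C_\eps.
\]
By interior parabolic estimates, each derivative of $\tilde U$, hence of $\tilde U^j$, is bounded at $(0,0)$. Thus $|\partial_{x'}^\beta\partial_\sigma^nU^j|\le CU^j\ell^{-|\beta|-2n}$ at $(x_0',\sigma_0)$. Since $\eps$ is arbitrary, (i) follows from \eqref{Usize}.

(ii) Let $\chi(x')$ be a cut-off function with small support, equal to $1$ near $0$. By \eqref{U} and \eqref{Usize}, there is $\Lambda'>0$ such that $p\chi U^{p-1}$ is of class $(\Lambda',K')$ for every $K'>2$, in $\R^l$ and with $\Gamma=\{0\}$. Choose $\gamma''\in(\gamma',\gamma)$ satisfying \eqref{nonres}, and then $K'>2$ with $(K'-2)\Lambda'\le\gamma''-\gamma'$. We have $|\chi F|\le C\rho^{\gamma''-2}\le C\sigma^{-1/2}\rho^{\gamma''-1}$. Proposition \ref{lin} gives a function $g$ such that $\cH g=-F$ and $|g|\le C\rho^{\gamma'}$ for small $\rho$.

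After rescaling $\mathcal Q$ to the unit cylinder, the potential $p\ell^2U^{p-1}$ and its derivatives are bounded, by (i). The source $\ell^2F$ and its derivatives are $O(\rho_0^{\gamma'})$. Interior estimates give $|\partial_{x'}^\beta\partial_\sigma^ng(x_0',\sigma_0)|\le C\rho_0^{\gamma'}\ell^{-|\beta|-2n}$. As $g$ does not depend on $\eps$, we conclude that $g\in\cS^{\gamma'}$.
\end{proof}

\subsubsection{Construction of the approximate solution}
We treat Theorem \ref{th1} and Theorem \ref{th2}(a) together. In the first case we set $r''=|x''|$. In the second, we set $l=0$, $x''=x$ and $r''=r$. Let
\[
\theta=\frac2K\in\Big(0,\frac12\Big].
\]
We work in a fixed small neighborhood $\{r''<r_2\}$ in which $\psi\le1$. For $j\in\R$, let $\cC^j$ be the class of smooth invariant functions $v(x'')$ on this set such that, for every multi-index $\beta$,
\[
|\partial^\beta v(x'')|\le C_\beta\,s^{\,j-(1-\theta)|\beta|}\quad\text{whenever }0<s\le1\text{ and }\psi(x'')\le s^2.
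\]
We have $1\in\cC^0$. If $v\in\cC^j$ and $\tilde v\in\cC^{j'}$, then by the Leibniz rule and (P1),
\begin{equation}\label{calc}
v\tilde v\in\cC^{j+j'},\qquad\Delta v\in\cC^{j-2+2\theta},\qquad\nabla v\cdot\nabla\tilde v\in\cC^{j+j'-2+2\theta}.
\end{equation}

\begin{lem}[Estimates on $\psi$]\label{glaeser}
We have $\psi\in\cC^2$.
\end{lem}

\begin{proof}
Since $0\le\psi\le C(r'')^4$, the derivatives of $\psi$ of order at most $3$ vanish on $\{r''=0\}$. Hence $|D^2\psi|\le C(r'')^2$ and $|D^3\psi|\le Cr''$. For the gradient, we use Glaeser's argument \cite{Gl}. At a point where $r''>0$ and $\nabla\psi\ne0$, move by $\ell=\sqrt\psi/r''\le Cr''$ in the direction of $-\nabla\psi$. Taylor's formula gives $0\le\psi-\ell|\nabla\psi|+C\ell^2(r'')^2$, that is,
\[
|\nabla\psi|\le Cr''\sqrt\psi.
\]
If $\psi\le s^2\le1$, then $r''\le C\psi^{1/K}\le Cs^\theta$. Therefore
\[
|\nabla\psi|\le Cs^{1+\theta},\qquad|D^2\psi|\le Cs^{2\theta},\qquad|D^3\psi|\le Cs^\theta\le Cs^{3\theta-1}.
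\]
For $|\beta|\ge4$, the exponent $2-(1-\theta)|\beta|$ is nonpositive, and $\partial^\beta\psi$ is bounded.
\end{proof}

Let $\cA^\gamma$ be the set of finite sums of products $v(x'')g(x',\sigma)$, where $v\in\cC^j$ and $g\in\cS^{\gamma-j}$, the index $j$ depending on the term. These classes decrease as $\gamma$ increases, and have the following properties.
\begin{itemize}
\item[(A1)] $\cA^\gamma\cdot\cA^{\gamma'}\subset\cA^{\gamma+\gamma'}$, and $U^j\in\cA^{-j\alpha}$ by Lemma \ref{reg}(i).
\item[(A2)] $\cD\cA^\gamma\subset\cA^{\gamma-2+2\theta}$. This holds for each of the four terms of $\cD$, by \eqref{calc}, Lemma \ref{glaeser} and the inclusion $\partial_\sigma\cS^j\subset\cS^{j-2}$.
\item[(A3)] If $F\in\cA^{\gamma-2}$, there is $Y\in\cA^{\gamma-\theta/2}$ with $\cH Y=-F$. Indeed, $\cH$ does not act on $x''$, so Lemma \ref{reg}(ii) applies term by term.
\item[(A4)] In the region $\sigma\ge\psi(x'')$, an element of $\cA^\gamma$ is $O(\rho^{\gamma-\eps})$ for every $\eps>0$. To see this, take $s=\rho$ in the definition of $\cC^j$.
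\end{itemize}

\begin{proof}[Proof of Proposition \ref{app}]
$ $

\noindent\textbf{Step 1: Successive corrections.} Fix an integer $n_1\ge2$, and set
\[
\cN(W)=\sum_{i=2}^{n_1}\binom pi U^{p-i}W^i,\qquad\cF(W)=\cH W+\cN(W)+\cD(U+W).
\]
Let $\gamma_n=-\alpha+(n+2)\theta$. We claim that, for each $n\ge0$, there is $W_n$ such that
\begin{equation}\label{ind}
W_n\in\cA^{-\alpha+3\theta/2},\qquad\cF(W_n)\in\cA^{\gamma_n-2}.
\end{equation}
For $n=0$ we take $W_0=0$ and use (A1) and (A2). Assume \eqref{ind}. By (A3), there is $Y\in\cA^{\gamma_n-\theta/2}\subset\cA^{-\alpha+3\theta/2}$ with $\cH Y=-\cF(W_n)$. For $W_{n+1}=W_n+Y$, we get
\[
\cF(W_{n+1})=\cD Y+\cN(W_n+Y)-\cN(W_n).
\]
By (A2), $\cD Y\in\cA^{\gamma_n+3\theta/2-2}$. The other terms are products of $U^{p-i}Y$ with $i-1\ge1$ factors from $\cA^{-\alpha+3\theta/2}$. Since $(p-1)\alpha=2$, such a product has order
\[
-(p-i)\alpha+\gamma_n-\frac\theta2+(i-1)\Big(-\alpha+\frac{3\theta}2\Big)\ge\gamma_n+\theta-2=\gamma_{n+1}-2.
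\]
This proves the claim.

\medskip
\noindent\textbf{Step 2: The rest term in case (i).} Let $\Phi_0(x,\tau)=(U+W_n)(x,\tau+\psi(x''))$. At $\sigma=\tau+\psi(x'')$ and for small $d$, we have
\begin{equation}\label{rhod}
cd^K\le\rho^2=\tau+\psi(x'')+|x'|^2\le Cd^2.
\end{equation}
So $\Phi_0$ is defined, smooth and invariant for small $d$. By \eqref{ind}, (A4) and \eqref{Usize}, we have $|W_n|\le C\rho^\theta U$ there. Together with \eqref{U}, this shows that $\Phi_0/\varphi\to1$ as $d\to0$. We now use \eqref{chain}, the equation of $U$, and Taylor's formula for $(1+W_n/U)^p$. They give
\[
|\cR(\Phi_0)|\le|\cF(W_n)|+CU^p\rho^{(n_1+1)\theta}\le C\rho^{\gamma_n-3}+C\rho^{(n_1+1)\theta-p\alpha-1}.
\]
Given $M\ge2$, we choose $n_1$ and then $n$ so that both exponents are at least $M-2$. By \eqref{rhod}, $|\cR(\Phi_0)|\le Cd^{M-2}$ for small $d$.

\medskip
\noindent\textbf{Step 3: The rest term in case (ii).} Near $\Gamma_i$, let $l=\dim E_i$, and regard the model solution in $\R^l$ as a function of the radius. We set $\Phi_0(x,\tau)=U(r(x),\tau)$, which is invariant and smooth by (P1) and (P2). By \eqref{U}, $\Phi_0/\varphi\to1$ as $d\to0$. Since $|\nabla r|=1$, we get from (P2) and Lemma \ref{reg}(i) that
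\[
|\cR(\Phi_0)|=\Big|\Big(\Delta r-\frac{l-1}r\Big)\partial_rU\Big|\le Cd^{-\alpha-3/2}.
\]
This is the required bound with $M=\frac12-\alpha$.

\medskip
\noindent\textbf{Step 4: Truncation.} In both cases, choose $r_3<r_0/4$ and $\tau_*$ so small that the above estimates hold, and $0<\Phi_0\le3\varphi$, for $r\le3r_3$ and $\tau\le\tau_*$. Set $\Phi=\chi_0(r/r_3)\Phi_0$. For $r\le r_3$ we have $\cR(\Phi)=\cR(\Phi_0)$. For $r_3\le r\le2r_3$, both $d$ and $\rho$ are bounded from below, so $\Phi_0$ and its derivatives are bounded. Hence $|\cR(\Phi)|\le Cd^{M-2}$ everywhere.

It remains to find the class of $p\Phi^{p-1}$. On the support of $\Phi$, the explicit function $(\varphi/\kappa)^{1-p}$ is at least $\tau$ and at least $cd^K$. Here $K$ is the given exponent in case (i), and any $K>2$ in case (ii). Since $\Phi\le3\varphi$, this gives \eqref{V12} with $\Lambda=p(3\kappa)^{p-1}=3^{p-1}p/(p-1)$. Finally, $(\varphi/\kappa)^{1-p}=\tau(1+o(1))$ as $\tau\to0$, uniformly for $r/\sqrt\tau$ bounded. This gives \eqref{V3}.
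\end{proof}

\section{Blow-up set and final profile}

\begin{proof}[Proof of Theorems \ref{th1} and \ref{th2}]
Let $\Lambda$ be as in Proposition \ref{app}. For Theorem \ref{th1} and Theorem \ref{th2}(a), the numbers $K$ and $L$ are fixed. We take $M$ so large that the interval in \eqref{mu} is not empty. For Theorem \ref{th2}(b), we have $M=\frac12-\alpha$. We take $K>2$ so close to $2$ that $L+(L+K-2)/\nu<\frac12$, and the interval is again not empty.

For every small $T$, Propositions \ref{app} and \ref{trap} give a solution $u$ on $[0,T)$, with initial data as required, such that
\[
|u-\Phi|\le d^\mu\quad\text{for some }\mu>-\alpha.
\]
For small $d$ we have $\varphi\ge cd^{-\alpha}$, hence $d^\mu=o(\varphi)$. Since $\Phi/\varphi\to1$, we get $u/\varphi\to1$ as $d\to0$. This is \eqref{prof1}, respectively \eqref{prof2}. In particular, $u(a,t)\to\infty$ as $t\to T$ for every $a\in\Gamma$.

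On the other hand, \eqref{V12} gives $u\le Cd^{-K/(p-1)}+d^\mu$. Thus $u$ is bounded on $\{r\ge\delta\}\times[0,T)$ for every $\delta>0$, and the blow-up set is exactly $\Gamma$. By interior parabolic estimates, $\partial_tu$ is bounded on $\{r\ge2\delta\}\times[T/2,T)$, so $u^*$ exists outside $\Gamma$. Its behavior near $\Gamma$ follows by letting $t\to T$ in \eqref{prof1} or \eqref{prof2}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co1}]
We may take $a=0$. For (i), apply Theorem \ref{th1} with $l=0$ and
\[
\psi(x)=\frac{B(x)}{p-1}+|x|^{m+2}.
\]
Then $\psi(\tau^{1/m}z)/\tau\to B(z)/(p-1)$ locally uniformly, and \eqref{prof1} gives \eqref{flat}.

For (ii) with $l<N$, apply Theorem \ref{th1} with $\psi=|x''|^4$. At $x=z\sqrt{\tau|\log\tau|}$ we have, locally uniformly in $z$,
\[
\frac{\psi(x'')}\tau\to0,\qquad\frac{\omega(|x'|)}\tau\to\frac{p-1}{4p}|z'|^2.
\]
So \eqref{prof1} gives \eqref{log}. The case $l=N$, which was already known, follows in the same way from Theorem \ref{th2}(b) with $\Gamma=\{0\}$.
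\end{proof}

\begin{proof}[Proof of Corollary \ref{co2}]
We apply Theorem \ref{th2}(a) with $\psi=r^4$. A helix is an orbit of a closed one-parameter group of screw motions. The sets in (ii) are orbits of closed subgroups of $SO(2)\times SO(2)$. By \cite{Mo}, a homogeneous space of a compact Lie group is diffeomorphic to an orbit of a finite dimensional orthogonal representation of that group, which gives (iii). The sets in (iv) are admissible leaves of kind (I), by \cite{Mu}.
\end{proof}

\appendix

\section{The properties of the leaves}

We check (P1)--(P3). The smoothness of $r^2$ and the expansion of $\Delta r$ hold in a tubular neighborhood of any submanifold. The bounds are uniform because each $\Gamma_i$ is homogeneous or compact. The last assertion of (P1) follows from the invariance of the heat flow. Indeed, after multiplying $v$ by a cut-off function of $r$, we have $\Delta v=\lim_{s\to0}(e^{s\Delta}v-v)/s$, and moreover $2\nabla v\cdot\nabla\tilde v=\Delta(v\tilde v)-v\Delta\tilde v-\tilde v\Delta v$.

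\medskip
\noindent\textbf{Case (H).} Isometries preserve distances and commute with $e^{s\Delta}$, which gives (P1). A closed group of isometries acts properly, so its orbits are closed embedded submanifolds. By homogeneity, distinct orbits are at positive distance from each other, and each has a tubular neighborhood of constant radius. Property (P2) is then the slice theorem \cite{Pa}, where $G_i$ is the stabilizer of $a_i$ acting on $E_i$. The map $G\to\Gamma_i$, $R\mapsto Ra_i$, is a submersion. Hence there is a smooth family $R_\zeta\in G$, defined for small $\zeta\in E_i^\perp$, with $R_0=\mathrm{Id}$ and $R_\zeta a_i=a_i+\zeta+O(|\zeta|^2)$. Then $\Xi_i(\zeta+z)=R_\zeta(a_i+z)$ satisfies (P3).

\medskip
\noindent\textbf{Case (I).} On the unit sphere $\mathbb S$, the assumptions on $P$ read
\[
|\nabla_{\mathbb S}P|^2=q^2(1-P^2),\qquad\Delta_{\mathbb S}P=c_P-q(q+N-2)P.
\]
By the first identity, $P=\cos(q\phi)$ with $0\le\phi\le\pi/q$, and $|\nabla_{\mathbb S}\phi|=1$ where $|P|<1$. The spherical distance from a point to the level set $\{\phi=\phi_i\}$ is therefore $|\phi-\phi_i|$. It follows that $r$ is invariant.

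By both identities, the polynomials in $P$ of degree at most $n$ form a space stable under $\Delta_{\mathbb S}$. This space is thus spanned by invariant spherical harmonics. For a spherical harmonic $H$, the heat semigroup preserves the functions of the form $w(|x|)H(x/|x|)$. By the Weierstrass theorem, a continuous invariant function with exponential growth is a dominated limit, outside the origin, of finite sums of such functions with $H$ invariant. This proves (P1).

Finally, let $\Pi(x)=(|x|^2,P(x))$. This map is a submersion near $\Gamma_i$, and the kernel of $D\Pi(a_i)$ is $E_i^\perp$. So $z\mapsto\Pi(a_i+z)$ is a local diffeomorphism from $E_i$ to $\R^2$. Together with the invariance of $r$, this gives (P2) with $G_i$ trivial. For (P3), let $\Xi_i(\zeta+z)$ be the point $x$ near $a_i$ such that $\Pi(x)=\Pi(a_i+z)$ and the component of $x-a_i$ in $E_i^\perp$ is $\zeta$. By the inverse function theorem, $\Xi_i$ is well defined and smooth, and $D\Xi_i(0)=\mathrm{Id}$.

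\end{document}
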